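# The Arveson–Douglas conjecture for coherent analytic sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the quotient of a Sobolev–Bergman space on a strictly pseudoconvex domain by a submodule associated with a coherent analytic sheaf. We show that its commutators lie in the weak Schatten class $\mathcal S^{n,\infty}$, where $n$ is the dimension of the zero variety. No homogeneity, algebraicity, smoothness or transversality is assumed. The exponent is exact whenever the variety has dimension $n\ge2$ inside the domain.

## 1. Introduction

The Drury–Arveson space $H^2_d$ is the Hilbert space of holomorphic functions on the unit ball $\mathbb B^d\subset\mathbb C^d$ with reproducing kernel $(1-\langle z,w\rangle)^{-1}$. The operators $M_j:f\mapsto z_jf$ turn $H^2_d\otimes\mathbb C^N$ into a module over the polynomials. For a closed submodule $\mathcal M$, the quotient module is described by the compressions
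$$S_j=P_{\mathcal M^\perp}M_j|_{\mathcal M^\perp},\qquad j=1,\dots,d.$$
Write $\mathcal S^p$ for the Schatten class and $\mathcal S^{p,\infty}$ for the operators whose singular values satisfy $s_i=O(i^{-1/p})$. Thus $\mathcal S^p\subset\mathcal S^{p,\infty}\subset\mathcal S^q$ for $q>p$. The following is due to Arveson [1] and, with this exponent, to Douglas [10].

**Arveson–Douglas Conjecture.** *If $\mathcal M$ is generated by homogeneous polynomials whose zero variety has dimension $n$, then $[S_j,S_l^*]\in\mathcal S^q$ for all $q>n$.*

For $N>1$, the zero variety is the set where the generators fail to span $\mathbb C^N$.

Guo and K. Wang [17] treated principal ideals and the case $d\le3$. Engliš and Eschmeier [14] treated the functions vanishing on a homogeneous variety that is smooth outside the origin, in a whole scale of spaces on the ball. Nonhomogeneous varieties that are smooth at the boundary and transversal to it were studied in [7], [12], [14], [22], and principal submodules on strictly pseudoconvex domains in [11]. The conjecture itself has recently been proved by Bruce and Dor-On [4] and by Ding, Fang and Tang [8], in both cases with the conclusion $\mathcal S^{n,\infty}$.

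The closest result to ours is a further paper of Ding, Fang and Tang [9]. It gives $\mathcal S^q$, $q>n$, for the closure of an arbitrary polynomial submodule in the spaces with kernels $(1-\langle z,w\rangle)^{-\sigma}$, $\sigma\ge1$. The endpoint $\mathcal S^{n,\infty}$ is obtained there for one explicit family in four variables and is left open in general.

The question has a natural setting in which polynomials play no role. Let $\Omega\subset\mathbb C^d$ be a bounded strictly pseudoconvex domain with smooth boundary. For $\alpha\in\mathbb R$, let $A^2_\alpha$ consist of the $\mathbb C^N$-valued holomorphic functions in the Sobolev space $W^{-\alpha/2}(\Omega)$. As in [14], we admit any inner product
$$\langle f,g\rangle=\langle T_Y\gamma f,\gamma g\rangle_{L^2(\partial\Omega)},\tag{1}$$
where $\gamma$ takes boundary values and $T_Y$ is a positive selfadjoint elliptic generalized Toeplitz operator of order $-\alpha-1$, acting componentwise. This includes the weighted Bergman spaces ($\alpha>-1$) and the Hardy space ($\alpha=-1$). On the ball it includes all the spaces of [14], in particular $H^2_d$ ($\alpha=-d$); see [14, §4].

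Let $\mathcal I\subset\mathcal O^N$ be a coherent analytic subsheaf on a neighbourhood of $\overline\Omega$, and let $V=\operatorname{supp}(\mathcal O^N/\mathcal I)$. By $\mathcal O(\overline\Omega)$ and $\mathcal I(\overline\Omega)$ we mean sections defined near $\overline\Omega$.

**Main Theorem.** *Let $\alpha\in\mathbb R$ and $1\le n\le d$, and suppose $\dim_zV\le n$ for all $z\in\overline\Omega$. Let $\mathcal M\subset A^2_\alpha$ be a closed subspace, invariant under multiplication by $\mathcal O(\overline\Omega)$, such that*
$$\mathcal I(\overline\Omega)\subset\mathcal M\subset\mathcal I(\Omega).\tag{2}$$

(a) *For all $j,l$, we have $[P_{\mathcal M},M_j]\in\mathcal S^{2n,\infty}$ and $[S_j,S_l^*]\in\mathcal S^{n,\infty}$.*

(b) *If $\dim(V\cap\Omega)=n\ge2$, then $\sum_j[S_j,S_j^*]\notin\mathcal S^n$.*

On the ball, the closure of a polynomial submodule satisfies (2) for the sheaf it generates, by Cartan's Theorem B and Taylor approximation. So (a) supplies the endpoint missing in [9], and does so for every real $\alpha$.

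The theorem also applies to the functions vanishing on $V\cap\Omega$, where $V$ is any analytic subset of a neighbourhood of $\overline\Omega$. Components that miss $\Omega$ can then be discarded. If $n=\dim(V\cap\Omega)\ge2$, the commutators therefore all lie in $\mathcal S^q$ *if and only if* $q>n$.

The proof has two ingredients. The first is a division theorem that is uniform on small ellipsoids (Section 2), which yields $L^2$ estimates for $\bar\partial$ with values in $\mathcal I$ (Section 3). The approach to essential normality through division is due to Shalit [20] and, in local form, to Y. Wang [21]. The scheme of Section 3, a resolution equipped with local Gram metrics, is the one used on projective space in [8], and it has its roots in [18, §7.6]. The uniformity in [8] comes from Hilbert and Quot schemes, which are not available here.

These estimates require a strongly vanishing weight. The second ingredient, which gives all $\alpha$ and the endpoint, is to apply them to $\mathcal I\oplus\mathcal O$ with a metric built from the function $f\in\mathcal M$ being estimated. After preparations in Section 4, this is done in Section 5 for functions of high frequency. Section 6 completes the proof.

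## 2. Uniform division

Write $\Omega=\{\rho>0\}$, where $\rho\le\frac12$ is a smooth defining function and $-\rho$ is strictly plurisubharmonic near $\overline\Omega$. Put $\Omega^\delta=\{\rho>-\delta\}$. Fix a small $\delta_0>0$ such that $d\rho\neq0$ where $|\rho|\le10\delta_0$, and such that our hypotheses on $\rho$, $\mathcal I$ and $\dim V$ hold near the closure of $\Omega^{10\delta_0}$. We use Cartan's Theorems A and B and standard local analytic geometry freely [16], [18].

Let $U=\Omega^{\delta'}$ with $\delta_0<\delta'\le10\delta_0$. A *cell of type $L$* is a triple $(P,B,t)$ with the following properties. First, $0<t\le1$ and
$$P=w+A\mathbb B^d\subset\Omega^{\delta_0},\qquad\|A\|\le Lt^{1/2},\qquad\|A^{-1}\|\le L/t.\tag{3}$$
Second, $B$ is an $N\times N$ matrix such that the entries of $B$ and $B^{-1}$ are polynomials of degree at most $L$, with coefficients bounded by $Lt^{-L}$. We put $\theta P=w+\theta A\mathbb B^d$ and $\|g\|_{\theta P}=\sup_{\theta P}|Bg|$.

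**Lemma 1.** *Let $W\subset\mathcal O(U)^N$ be a finite-dimensional normed space, and fix $L$ and $\theta\in(0,1]$. There is $C$ such that, for all cells of type $L$ and all $s\in W$,*
$$C^{-1}t^C\|s\|\le\|s\|_{\theta P}\le Ct^{-L}\|s\|,\qquad\|s\|_P\le C\|s\|_{\theta P}.$$

*Proof.* By the identity theorem and compactness, the derivatives of $s$ at $w$ up to some fixed order control $\|s\|$, uniformly for $w\in\Omega^{\delta_0}$. Since $\theta P$ contains a ball of radius $\theta t/L$, Cauchy's estimates give the first inequality. The second is clear.

If $s'$ is the Taylor polynomial of $s$ at $w$ of a sufficiently large fixed degree, then (3) and the first inequality give $\|s-s'\|_P\lesssim\|s\|_{\theta P}$. As $Bs'$ is a polynomial of bounded degree, $\|s'\|_P\lesssim\|s'\|_{\theta P}$. The last inequality follows. ∎

**Proposition 2.** *Let $\mathcal J\subset\mathcal O_U^N$ be generated by $s_1,\dots,s_p\in\mathcal O(U)^N$, and fix $L$. There exist a finite-dimensional space $W\subset\mathcal J(U)$ and constants $\theta,C>0$ with the following property. For each cell of type $L$, every bounded $g\in\mathcal J(P)$ can be written on $\theta P$ as a finite sum $\sum a_ig_i$, with $a_i$ holomorphic, $g_i\in W$, and*
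$$\sum_i\sup_{\theta P}|a_i|\ \|g_i\|_{\theta P}\le C\|g\|_P.$$

The proof uses Grauert–Hironaka division with parameters (cf. [15]). It also uses the device of normalizing a series by its largest coefficient, familiar from local flattening and from [6].

*Proof.* Let $W_D$ consist of the sums $\sum p_ls_l$ with polynomials $p_l$ of degree at most $D$. If the proposition is false, then for each $k$ it fails with $W=W_k$, $\theta=1/k$, $C=k$ on some cell $(w_k+A_k\mathbb B^d,B_k,t_k)$. Fix a free ultrafilter on the integers; limits and the words "almost all" refer to it. It suffices to find fixed $D,\theta,C$ that work for almost all these cells. We may assume $w_k\to0$. Put $A_\infty=\lim A_k$ and $\varphi_k(\zeta)=w_k+A_k\zeta$.

*Step 1: the limit module.* Let $\mathcal R=\mathbb C\{\tau,z\}[\zeta]$, where $\tau$ is a finite list of parameters with assigned values $\tau_k\to0$. The list may be enlarged at will, so any bounded sequence of numbers is represented by a constant plus a parameter. In particular $\varphi_k=\varphi(\tau_k,\cdot)$ with $\varphi$ a polynomial.

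Call $G\in\mathcal R^N$ *admissible* if there is a ball $U'$ about $0$ on which
$$z\mapsto B_k(z)^{-1}G(\tau_k,z,\varphi_k^{-1}(z))$$
is a section of $\mathcal J$ for almost all $k$. Put $\tilde G(\tau,\zeta)=G(\tau,\varphi(\tau,\zeta),\zeta)$, and call $\tilde G(0,\cdot)$ the *limit* of $G$. For instance, the functions $t_k^LB_k(z)s_l(z)$ are represented by admissible elements $\Phi_l$.

The limits of admissible elements, over all lists of parameters, form a $\mathbb C[\zeta]$-module. Let $\mathcal N\subset\mathbb C\{\zeta\}^N$ be the $\mathbb C\{\zeta\}$-module they generate. Each element of $\mathcal N$ agrees to any prescribed order with a limit.

*Step 2: division with remainder.* Give the monomial $\zeta^\nu e_j$ the weight $\kappa\cdot\nu+\kappa'_j$, where the $\kappa_i,\kappa'_j$ are positive and rationally independent. The initial monomial of a nonzero series is its monomial of least weight. Let $\mathcal E$ be the set of initial monomials of elements of $\mathcal N$. By Dickson's lemma, $\mathcal E$ consists of the multiples of finitely many monomials $m_1,\dots,m_q$. Choose admissible $G_i$ whose limits have initial terms $m_i$.

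For $\eta>0$, let $\mathcal B$ be the Banach algebra of series with norm $\sum|a_\nu|\eta^{\kappa\cdot\nu}$, and let $\Delta$ be the polydisc with radii $\eta^{\kappa_i}$. Norm $\mathcal B^N$ by $\sum|f_{\nu j}|\eta^{\kappa\cdot\nu+\kappa_j'}$. Let $3\epsilon$ be the radius of a ball about $0$ that is relatively compact in a ball $U'$ serving for all $G_i$. Fix $\eta$ so small that $2\Delta\subset\min(1,\epsilon/L)\mathbb B^d$ and
$$\|\tilde G_i(\tau,\cdot)-m_i\|\le\tfrac12\|m_i\|\qquad\text{for $\tau$ near }0.$$

Assign each monomial of $\mathcal E$ to one $m_i$ dividing it. This splits each $f\in\mathcal B^N$ as $\sum a_im_i+R$, where $R$ has no monomials in $\mathcal E$ and $\|f\|=\sum\|a_i\|\|m_i\|+\|R\|$. The operator $f\mapsto\sum a_i\tilde G_i(\tau,\cdot)+R$ is within $\frac12$ of the identity. Inverting it, we obtain
$$f=\sum_ia_i(\tau,f)\,\tilde G_i(\tau,\cdot)+R(\tau,f).\tag{4}$$
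Here $a_i$ and $R$ are uniformly bounded linear operators in $f$, holomorphic in $\tau$, and $R(\tau,f)$ has no monomials in $\mathcal E$.

*Step 3: the remainder vanishes.* Take $f=\zeta^\nu\tilde\Phi_l(\tau,\cdot)$ in (4), and write $a_i(\tau,\zeta)$ and $R(\tau,\zeta)$ for the resulting functions. We claim that $R(\tau_k,\cdot)=0$ for almost all $k$.

Finitely many Taylor coefficients $c_j(\tau)$ of $R$ generate the ideal of all of them in $\mathbb C\{\tau\}$. By Krull's intersection theorem, $R=\sum c_jR_j$ with $R_j\in\mathbb C\{\tau,\zeta\}^N$. If the claim fails, then $\varepsilon_k=\max_j|c_j(\tau_k)|>0$ for almost all $k$. With $\gamma_j=\lim c_j(\tau_k)/\varepsilon_k$, the series
$$R_\infty=\lim R(\tau_k,\cdot)/\varepsilon_k=\sum_j\gamma_jR_j(0,\cdot)$$
has a coefficient of modulus one and has no monomials in $\mathcal E$. We get a contradiction by showing that $R_\infty\in\mathcal N$.

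By (4), there are $H_i\in\mathbb C\{\tau,z,\zeta\}^N$ such that, with $b=1$,
$$b\,\zeta^\nu\Phi_l-\sum_ia_iG_i-\sum_jc_jR_j=\sum_i\bigl(z-\varphi(\tau,\zeta)\bigr)_iH_i.\tag{5}$$
Regard (5) as a homogeneous linear system over $\mathcal R$ in the unknowns $b,a_i,R_j,H_i$. The ring $\mathbb C\{\tau,z,\zeta\}$ is flat over $\mathcal R$, because it and the localization of $\mathcal R$ at the origin are Noetherian local rings with the same completion. Our solution is therefore a $\mathbb C\{\tau,z,\zeta\}$-linear combination of solutions $(b',a_i',R_j',H_i')$ with entries in $\mathcal R$.

For such a solution, (5) is polynomial in $\zeta$. We may thus substitute $\tau=\tau_k$ and $\zeta=\varphi_k^{-1}(z)$ for all $z$ in a fixed ball. This shows that $\sum_j(c_j(\tau_k)/\varepsilon_k)R'_j$ is admissible, the bounded coefficients being represented by new parameters. Its limit is $\sum\gamma_j\tilde R_j'(0,\cdot)$, and $R_\infty$ is a $\mathbb C\{\zeta\}$-linear combination of these limits. The claim follows.

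The Taylor coefficients of the remainders, for all $\nu$ and $l$, are holomorphic on one neighbourhood of $\tau=0$. Near $0$, their common zero set is cut out by finitely many of them. Hence, for almost all $k$, the claim holds for all $\nu,l$ simultaneously. By continuity, $R(\tau_k,\cdot)$ vanishes on $\mathcal K_k=\sum_l\mathcal B\,\tilde\Phi_l(\tau_k,\cdot)$. By Theorem B, $\mathcal K_k$ contains $(B_kg)\circ\varphi_k$ for every $g\in\mathcal J(\varphi_k(2\Delta))$.

*Step 4: truncation.* The sections $B_k^{-1}G_i(\tau_k,z,\varphi_k^{-1}(z))$ are $O(t_k^{-C})$ on compact subsets of $U'$. By Theorem B and the open mapping theorem, they equal $\sum b_ls_l$ with $|b_l|\lesssim t_k^{-C}$ for $|z|<3\epsilon$. Replace each $b_l$ by its Taylor polynomial of degree $D$ at $w_k$, and call the result $g_{ik}\in W_D$.

Since $\varphi_k(2\Delta)$ lies within $\epsilon t_k^{1/2}$ of $w_k$, the difference
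$$(B_kg_{ik})\circ\varphi_k-\tilde G_i(\tau_k,\cdot)\in\mathcal K_k$$
has norm $O(2^{-D}t_k^{D/2-C'})$. For a large fixed $D$, (4) therefore writes each $f\in\mathcal K_k$ as $\sum a_i\cdot(B_kg_{ik})\circ\varphi_k+f_1$, with $\|a_i\|\lesssim\|f\|$, $f_1\in\mathcal K_k$ and $\|f_1\|\le\frac12\|f\|$. Iteration removes $f_1$. Taking $f=(B_kg)\circ\varphi_k$ and $\theta\mathbb B^d\subset\Delta$ completes the proof. ∎

## 3. The $\bar\partial$-equation in a coherent sheaf

We use the following form of the Hörmander–Demailly theorem. It is [5, Théorème 4.1], applied to $(d,q)$-forms, with $u$ the minimal solution.

**(H)** *Let $\omega$ be a Kähler form on a pseudoconvex domain in $\mathbb C^d$, and let $E$ be a Hermitian holomorphic bundle with curvature at least $\omega\otimes I$ in the sense of Nakano. If $g$ is a smooth, square-integrable, $\bar\partial$-closed $E$-valued $(0,q)$-form with $q\ge1$, then $g=\bar\partial u$, where $u$ is smooth, depends linearly on $g$, and satisfies $\int|u|_\omega^2\le\int|g|^2_\omega$.*

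Integrals are with respect to Lebesgue measure unless indicated otherwise.

For $0\le\delta\le\delta_0$, put $r=\rho+\delta$ and $\omega=-i\partial\bar\partial\log r$ on $\Omega^\delta$. Thus
$$|\xi|^2_{\omega(w)}=\frac{-\partial\bar\partial\rho_w(\xi,\bar\xi)}{r(w)}+\frac{|\partial\rho_w(\xi)|^2}{r(w)^2}.$$
Let $P_w(\epsilon)=\{z:|z-w|_{\omega(w)}<c_0\epsilon\}$ and $P_w=P_w(1)$. By Taylor's formula, we can choose $c_0$ independently of $w$ and $\delta$ so that, on $P_w$, both $r$ and $|\cdot|_\omega$ stay within a factor $2$ of their values at $w$. The ellipsoid $P_w$ has volume comparable to $r(w)^{d+1}$, and it satisfies (3) with $t=r(w)$ and a fixed $L$.

For each small $\epsilon$ there is a locally finite partition of unity $\chi_a\in C_c^\infty(P_{w_a}(\epsilon))$ with bounded overlap, whose first and second derivatives in $\omega$-unit directions are bounded uniformly in $\delta$ [19, Theorem 1.4.10].

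A continuous Hermitian metric $|\cdot|_z$ on $\Omega^\delta\times\mathbb C^N$ is *of type $L$* if for each $w$ there is a matrix $B_w$, as in the definition of a cell with $t=r(w)$, such that
$$L^{-1}|B_w(z)v|\le|v|_z\le L|B_w(z)v|\qquad\text{for }z\in P_w(1/L).$$

**Proposition 3.** *Let $\mathcal J\subset\mathcal O^N$ be coherent near the closure of $\Omega^{\delta_0}$, and fix $L$. There are $b_0$ and $C$ such that the following holds for all $b\ge b_0$, all $0<\delta\le\delta_0$ and all metrics of type $L$ on $\Omega^\delta$. Let $\chi\in C^\infty(\Omega^\delta)$, and let $x$ be a section of $\mathcal J$ over the union of the $P_w$, $w\in\operatorname{supp}\chi$. Then there is $y\in\mathcal J(\Omega^\delta)$ with*
$$\int|y-\chi x|^2r^b\le C\int|\bar\partial\chi(w)|_\omega^2\,\Bigl(\operatorname*{avg}_{P_w}|x|^2\Bigr)\,r(w)^b\,dw.\tag{6}$$

*Proof.* Assume that the right side is finite. Put $\mathcal J_0=\mathcal J$ and $\epsilon_1=1/(8L)$. By Theorem A, Proposition 2 applies to the cells $(P_w(\epsilon_1),B_w,r(w))$. It gives a space $W_1$ and a constant $\theta_1$. Let $v_1:\mathcal O\otimes W_1\to\mathcal J_0$ be the evaluation map.

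Give $W_1$ the norms $|s|_w^2=\operatorname{avg}_{P_w(1/L)}|s(z)|_z^2$. By Lemma 1 and the mean value inequality, $|s|_w$ is comparable to $\sup_{P_w(\epsilon)}|s(z)|_z$ for each fixed $\epsilon\le1/L$. Consequently $|s|_z\asymp|s|_w$ for $z\in P_w(1/(4L))$.

Patching these norms with a partition of unity gives an equivalent smooth metric. In a basis orthonormal at $w$, its matrix has bounded first and second derivatives at $w$ in $\omega$-unit directions. Its curvature is therefore bounded relative to $\omega$. The map $v_1$ is pointwise bounded. By Lemma 1, the new metric is of some fixed type $L_1$, with constant matrices $B_w$.

Now repeat the construction with the coherent sheaf $\mathcal J_1=\ker v_1$, and so on, shrinking $U$ slightly each time. We obtain spaces $W_1,\dots,W_d$ with metrics of bounded curvature, and pointwise bounded maps $v_q:\mathcal O\otimes W_q\to\mathcal J_{q-1}$ with kernels $\mathcal J_q$. A bounded section of $\mathcal J_{q-1}$ on $P_w(\epsilon_q)$ lifts through $v_q$ on $P_w(\theta_q\epsilon_q)$, with a uniform bound. At each stage we take $\epsilon_{q+1}\le\min(\theta_q\epsilon_q/8,\,1/L_q)$. Choose $b_0$ so that (H) applies to all these metrics multiplied by $r^b$, $b\ge b_0$.

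Take a partition of unity $(\chi_a)$ with $\epsilon$ much smaller than $\theta_d\epsilon_d$. We consider only tuples of indices whose sets $P_{w_a}(\epsilon)$ meet $\operatorname{supp}\chi$ and have a common point. Lift successively,
$$v_1c_{a}=x,\qquad v_{q+1}c_{a_0\dots a_q}=\sum_{i=0}^q(-1)^ic_{a_0\dots\widehat{a_i}\dots a_q}\qquad(1\le q<d).$$
This is possible because the alternating sum is defined on $P_{w_{a_0}}(\epsilon_{q+1})$ and is killed by $v_q$. Near $\operatorname{supp}\chi$, the forms
$$\eta_q=\sum c_{a_0\dots a_q}\,\chi_{a_0}\,\bar\partial\chi_{a_1}\wedge\dots\wedge\bar\partial\chi_{a_q}$$
satisfy $v_1\eta_0=x$ and $\bar\partial\eta_{q-1}=v_{q+1}\eta_q$. On $\operatorname{supp}\chi$ we have $|\eta_q(w)|_\omega^2\lesssim\operatorname{avg}_{P_w}|x|^2$.

Put $g_q=\bar\partial\chi\wedge\eta_{q-1}$. Then $v_1g_1=\bar\partial(\chi x)$ and $\bar\partial g_q=-v_{q+1}g_{q+1}$, while $\bar\partial g_d=0$ for reasons of degree. Using (H), solve in descending order
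$$\bar\partial u_d=g_d,\qquad\bar\partial u_q=g_q+v_{q+1}u_{q+1}.$$
The right sides are closed because consecutive maps $v_q$ compose to zero. The function $y=\chi x-v_1u_1$ is holomorphic and satisfies (6).

Locally $y$ is a combination of sections of $\mathcal J$ with smooth coefficients. Taking the holomorphic parts of their Taylor series at $w$ gives $y\in\mathcal J_w+\mathfrak m_w^i\mathcal O_w^N$ for every $i$. By Krull's theorem, $y\in\mathcal J_w$. ∎

## 4. Sobolev–Bergman spaces and dyadic decompositions

We recall the facts we need from [2], [3], [13]; they are collected in [14, §§2–3]. For $a\in\mathbb R$ and an integer $m\ge0$ with $a+2m>-1$, the expression
$$\|f\|_a^2=\sum_{|\nu|\le m}\int_\Omega|\partial^\nu f|^2\rho^{a+2m}\tag{7}$$
is an equivalent norm on $A^2_a$. Its inner product $\langle\cdot,\cdot\rangle_a$ has the form (1).

Generalized Toeplitz operators are the compressions of classical pseudodifferential operators on $\partial\Omega$ to the Hardy space. They are closed under products and under inverses of invertible elliptic elements. Orders add and principal symbols multiply. An operator of order $0$ with vanishing principal symbol has order at most $-1$, and so maps $A^2_{a+2}$ boundedly into $A^2_a$ for every $a$.

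The adjoint of $M_j$ for (1) is $T_Y^{-1}T_{\bar z_j}T_Y$, which has order $0$ and symbol $\bar z_j$. Hence:

**(T)** *The commutator $[M_j,M_l^*]$, and the difference of the adjoints of $M_j$ for any two inner products of the form (1), map $A^2_{a+2}$ boundedly into $A^2_a$ for all $a$.*

From now on, $M_j^*$ is the adjoint for the given inner product on $A^2_\alpha$. We fix $m\ge1$ in (7) with $\alpha+2m\ge4$.

Put $\delta_k=2^{-k}\delta_0$, and let $\Omega_k$, $r_k$, $P^k_w$ be the objects of Section 3 for $\delta=\delta_k$. For a function $h$, not necessarily holomorphic, set
$$[h]_{k,b}^2=\int_{\Omega_k}|h|^2\,r_k^\alpha\,(4r_k/\delta_k)^b,\qquad[h]_k=[h]_{k,\beta}.\tag{8}$$
The number $\beta\ge|\alpha|+4$ will be fixed in Section 5. Note that $[h]_{k+1}\le2^{\beta/2}[h]_k$. Let $[h]_k^\circ$ be defined like $[h]_{k,3}$, but with the integral taken only over $\Omega_{k+1}$. Then $[h]^\circ_k\le[h]_{k,b}$ for $b\ge3$.

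A holomorphic $h$ with $[h]_k\le1$ should be thought of as having frequency about $2^k$. Implicit constants never depend on $k$ or on the functions involved.

**Lemma 4.** *Let $h,h'$ be holomorphic on $\Omega_{k+1}$. Then*
$$\|h\|_a\lesssim\delta_k^{(a-\alpha)/2}[h]_k^\circ\qquad(-2\le a-\alpha\le3),\tag{9}$$
$$\|h'-M_j^*h\|_a\lesssim\delta_k^{(a-\alpha)/2}\bigl([h'-\bar z_jh]_k^\circ+\delta_k^{1/2}[h]_k^\circ\bigr)\qquad(-2\le a-\alpha\le1).\tag{10}$$
*Moreover, for holomorphic functions $g_k$ on $\Omega$,*
$$\|g_k\|_{\alpha\pm1}\le\delta_k^{\pm1/2}c_k\ \text{ for all }k\quad\Longrightarrow\quad\Bigl\|\sum g_k\Bigr\|_\alpha^2\lesssim\sum c_k^2.\tag{11}$$

*Proof.* For $w\in\Omega$ we have $P_w^k\subset\Omega_{k+1}$. For $|\nu|\le m$, Cauchy's estimates give
$$|\partial^\nu h(w)|^2\rho(w)^{a+2m}\lesssim r_k(w)^a\operatorname*{avg}_{P^k_w}|h|^2.$$
Integration yields (9).

By (T) and (9), it suffices to prove (10) with $M_j^*$ replaced by the adjoint $Z$ of $M_j$ for $\langle\cdot,\cdot\rangle_a$. We have
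$$\langle h'-Zh,g\rangle_a=\sum_\nu\int(\partial^\nu h'-\bar z_j\partial^\nu h)\,\overline{\partial^\nu g}\,\rho^{a+2m}-\sum_\nu\nu_j\int\partial^\nu h\,\overline{\partial^{\nu-e_j}g}\,\rho^{a+2m}.$$
The second sum is $O(\|h\|_{a+2}\|g\|_a)$, because (7) with $m-1$ in place of $m$ is an equivalent norm. For the first sum, apply the Cauchy estimate at $w$ to the holomorphic function $h'-\bar w_jh$. On $P_w^k$ it satisfies $|h'-\bar w_jh|^2\lesssim|h'-\bar z_jh|^2+r_k|h|^2$. This proves (10).

Finally, for $k\ge i$ we have $|\langle g_k,g_i\rangle_\alpha|\le\|g_k\|_{\alpha+1}\|g_i\|_{\alpha-1}\le2^{-(k-i)/2}c_kc_i$, which gives (11). ∎

**Lemma 5.** *There are linear maps $f\mapsto f_k\in\mathcal O(\Omega_k)^N$ on $A^2_\alpha$ such that $f=\sum_{k\ge0}f_k$, $[f_0]_0\lesssim\|f\|_\alpha$, and*
$$[f_k]_k^2\lesssim\int_{\delta_k\le\rho\le4\delta_k}|\nabla^mf|^2\rho^{\alpha+2m}\qquad(k\ge1).\tag{12}$$

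*Proof.* We use the standard almost analytic extension. Let $T(p,z)$ be the Taylor polynomial of $f$ of degree $m-1$ about $p$, evaluated at $z$. It is holomorphic in both variables, and
$$|\partial_pT|\lesssim|z-p|^{m-1}|\nabla^mf(p)|.$$

Take collar coordinates $(\xi,\rho)$ near $\partial\Omega$, and a diffeomorphism $\vartheta:[-1,\infty)\to[1,\infty)$ with $\vartheta(t)=t$ for $t\ge2$. Define $\Theta_k:\Omega_k\to\Omega$ by $(\xi,\rho)\mapsto(\xi,\delta_k\vartheta(\rho/\delta_k))$, extended as the identity. Then $|\Theta_kz-z|\lesssim\delta_k$ and $\bar\partial\Theta_k=O(1)\bar\partial\rho+O(\delta_k)$, so that $|\bar\partial\Theta_k|_\omega\lesssim\delta_k$.

The function $\tilde f_k(z)=T(\Theta_kz,z)$ equals $f$ where $\rho\ge2\delta_k$. Elsewhere it satisfies $|\bar\partial\tilde f_k|_\omega\lesssim\delta_k^m|\nabla^mf|\circ\Theta_k$. By (H) with the weight $r_k^{\alpha+\beta}$, there is $v_k$ such that $\tilde f_k-v_k$ is holomorphic and
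$$[v_k]_k^2\lesssim\int_{\delta_k\le\rho\le2\delta_k}|\nabla^mf|^2\rho^{\alpha+2m}.$$

Put $f_0=\tilde f_0-v_0$ and $f_k=(\tilde f_k-v_k)-(\tilde f_{k-1}-v_{k-1})$. The difference $\tilde f_k-\tilde f_{k-1}$ vanishes where $\rho\ge4\delta_k$. Elsewhere, integrating $\partial_pT$ along a line $\xi=\text{const}$ bounds it by $C\delta_k^{m-1}\int_{\delta_k}^{4\delta_k}|\nabla^mf(\xi,t)|\,dt$. This proves (12). The bound for $f_0$ follows from interior estimates.

The series converges in $A^2_\alpha$ by (9) and (11). Its sum is $f$, because $v_k\to0$ in $L^2_{\rm loc}(\Omega)$. ∎

The dimension of $V$ enters the upper bound only through the next lemma.

**Lemma 6.** *For $k\ge0$ and $t\ge1$, the space of holomorphic $h$ with $[h]_k<\infty$ has a closed subspace $Y_{k,t}$ of codimension $O((2^kt)^n)$ with the following property. For each $h\in Y_{k,t}$ there is $\sigma\in\mathcal I(\Omega_{k+1})$ with*
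$$[h-\sigma]_{k+1}\lesssim e^{-t/16}[h]_k.$$

*Proof.* We first approximate $h$ by a function holomorphic on $\Omega_0$. Put $s=r_k/\delta_k$ and $g(s)=\sqrt{1+s^2}-2s$. Since $g''>0$ and $g'<-1$, the function $\psi=tg(s)$ is strictly plurisubharmonic on $\Omega_0$. Let $\chi$ be a smooth function of $s$, equal to $0$ for $s\le\frac18$ and to $1$ for $s\ge\frac14$. Then $\bar\partial\chi$ is bounded in the metric $i\partial\bar\partial\psi$.

By (H) there is $v$, linear in $h$, such that $G=\chi h-v$ is holomorphic on $\Omega_0$ and
$$\int_{\Omega_0}|v|^2e^{-\psi}\lesssim e^{-tg(1/4)}\delta_k^{-\alpha}[h]_k^2.$$
On $\Omega_{k+1}$ we have $s>\frac12$, hence $g(\frac14)-g(s)\ge s/2$. On $\Omega_0$ we have $|\psi|\lesssim2^kt$. Therefore
$$[h-G]_{k+1}\lesssim e^{-t/16}[h]_k,\qquad\|G\|_{L^2(\Omega_0)}\le e^{C2^kt}[h]_k.$$

Let $\Omega'=\Omega^{3\delta_0/4}$. By the local parametrization theorem, each point of $\overline{\Omega'}$ is the origin of affine coordinates $(z',z'')\in\mathbb C^n\times\mathbb C^{d-n}$ in which $\mathcal O^N/\mathcal I$ is annihilated by Weierstrass polynomials $p_i(z',z''_i)$, $1\le i\le d-n$. On a small polydisc, Weierstrass division makes $G$ congruent modulo $\mathcal I$ to a finite sum $\sum G_\nu(z')(z'')^\nu$, where $G_\nu$ depends linearly and boundedly on $G$.

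Cover $\overline{\Omega'}$ by finitely many of the concentric polydiscs of half the size, and require all the corresponding $G_\nu$ to vanish to order $\Lambda$ at $z'=0$. These are $O(\Lambda^n)$ linear conditions. They ensure that, on each member of the cover, $G$ is congruent to a function bounded by $C2^{-\Lambda}\|G\|_{L^2}$.

By Theorem B, $\mathcal O(\Omega')^N\to(\mathcal O^N/\mathcal I)(\Omega')$ is a surjection of Fréchet spaces, hence open. So there is $\sigma\in\mathcal I(\Omega')$ with $\sup_{\Omega_1}|G-\sigma|\lesssim2^{-\Lambda}\|G\|_{L^2}$. It remains to take for $\Lambda$ a sufficiently large fixed multiple of $\lceil2^kt\rceil$. ∎

## 5. The case of high frequencies

Since $|d\bar z_j|_\omega^2\lesssim r$, Proposition 3 with $\chi=\bar z_j$ has the following consequence whenever $\alpha+\beta-1\ge b_0$. For each $x\in\mathcal J(\Omega_k)$ there is $x'\in\mathcal J(\Omega_k)$ with
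$$[x'-\bar z_jx]_{k,\beta-1}\lesssim\delta_k^{1/2}[x]_k.\tag{13}$$
Here the norms (8) are formed with the given metric of type $L$.

If every $f\in\mathcal M$ had a dyadic decomposition into sections of $\mathcal I$, then (13) and (10) would suffice. Such a decomposition cannot be expected when boundary values matter. We therefore allow pieces of the form $\phi f-\sigma$, where $\phi$ is a scalar function and $\sigma$ is a section of $\mathcal I$.

**Proposition 7.** *The following holds for sufficiently large $\beta$. If $K\ge1$ and $f=\sum_{k\ge K}f_k\in\mathcal M$, with $f_k\in\mathcal O(\Omega_k)^N$ and $\sum[f_k]_k^2<\infty$, then*
$$\|P_{\mathcal M^\perp}M_j^*f\|^2\lesssim\delta_K\sum_k[f_k]_k^2.$$

*Proof.* Normalize the sum to be $1$, and put $f_k=0$ for $k<K$. For $k\ge K$ set
$$F_k=\sum_{i<k}f_i,\qquad u_k=f-F_k.$$
Let $\mu$ be the probability measure whose density is the sum of the integrands of the $[f_i]_i^2$, each extended by zero.

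*Step 1: a metric depending on $f$.* In this step all constants are independent of $\beta$. Let $\Gamma(w,\zeta)=|w-\zeta|^2+|\partial\rho_\zeta(w-\zeta)|$. For $w\in\Omega_k$ write $s=r_{k-1}(w)$, and define
$$\lambda_k(w)^2=s^{1-\alpha}\int\frac{d\mu(\zeta)}{(s+\Gamma(w,\zeta))^{d+2}}.\tag{14}$$
Then $s^{1-\alpha}\lesssim\lambda_k^2\le s^{-\alpha-d-1}$, and $\lambda_k\asymp\lambda_{k+1}$ on $\Omega_{k+1}$. Moving $w$ within $P^k_w$ changes $s$ and $s+\Gamma(w,\zeta)$ by bounded factors, so $\lambda_k\asymp\lambda_k(w)$ on $P_w^k$. Directly from (14),
$$\mu\{\zeta:\Gamma(w,\zeta)\le t\}\le\lambda_k(w)^2s^{\alpha-1}(s+t)^{d+2}.\tag{15}$$
The set of $w$ with $|\rho(w)|\le9\delta_0$ and $\Gamma(w,\zeta)<t$ has volume $O(t^{d+1})$. Fubini's theorem thus gives
$$\delta_k^\alpha\int_{\Omega_k\cap\{\rho\le9\delta_k\}}\lambda_k^2\lesssim1.\tag{16}$$

Suppose $w\in\Omega_k\cap\Omega_{i+1}$ and $r_i(w)\ge s/3$. On $P^i_w$ we have $(4r_i/\delta_i)^\beta\ge r_i/\delta_i$ and $\Gamma(w,\cdot)\lesssim r_i(w)$. The mean value inequality and (15) give
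$$\sup_{P^i_w(1/2)}|f_i|^2\lesssim\lambda_k(w)^2\,\frac{\delta_i}{r_i(w)}\Bigl(\frac{r_i(w)}s\Bigr)^{1-\alpha}.\tag{17}$$
In particular,
$$|f_k|\lesssim\lambda_k\ \text{ on }\Omega_{k+1},\qquad|u_k|\lesssim\lambda_k\ \text{ where }\rho\ge\delta_k.\tag{18}$$

Now let $i<k$ and $w\in\Omega_k$. Then (17) applies, $r_i(w)\gtrsim s+\delta_i$, and
$$P^k_w(\tfrac14)\subset P^i_w\bigl(\tfrac14(s/r_i(w))^{1/2}\bigr).$$
Fix an integer $m'\ge\max(1,2-\alpha)$. On $P_w^k(\frac14)$, the function $f_i$ differs from its Taylor polynomial of degree $m'-1$ at $w$ by at most
$$C\Bigl(\frac s{r_i(w)}\Bigr)^{m'/2}\sup_{P^i_w(1/2)}|f_i|\lesssim\lambda_k(w)\frac{(s\delta_i)^{1/2}}{s+\delta_i}.$$
Summing over $i<k$, we obtain a polynomial $q_w$ of degree less than $m'$ with
$$|F_k-q_w|\lesssim\lambda_k(w)\qquad\text{on }P^k_w(\tfrac14).$$
By (17), $F_k$ is $O(s^{-C})$ there. Hence the coefficients of $q_w$, as well as $\lambda_k(w)^{\pm1}$, are $O(r_k(w)^{-C'})$.

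Give $\mathbb C^N\oplus\mathbb C$ over $\Omega_k$ the metric
$$|(g,\phi)|^2=|g-\phi F_k|^2+\lambda_k^2|\phi|^2.\tag{19}$$
The matrices $B_w(g,\phi)=(g-\phi q_w,\ \lambda_k(w)\phi)$ show that it is of a type $L$ independent of $f$, $k$ and $\beta$. We now fix $\beta$ so that $\alpha+\beta-1\ge b_0$ in Proposition 3, both for $\mathcal I\oplus\mathcal O$ with this $L$ and for $\mathcal I$ with the Euclidean metric.

For pairs $x=(g,\phi)$, the norms $[x]_{k,b}$ will refer to (19). By (18) and $\lambda_k\asymp\lambda_{k+1}$, we have $[x]_{k+1}\lesssim[x]_k$.

*Step 2: approximating $(F_k,1)$.* We claim that there are $y_k\in(\mathcal I\oplus\mathcal O)(\Omega_k)$, with $y_K=(0,1)$, such that
$$x_k=(F_k,1)-y_k\quad\text{satisfies}\quad[x_k]_k\lesssim1.\tag{20}$$
For $k=K$ we have $x_K=0$. For $k>K$, let $\chi$ be a fixed smooth function of $\rho/\delta_k$, equal to $0$ for $\rho\le3\delta_k$ and to $1$ for $\rho\ge4\delta_k$.

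By (2), the pair $(f,1)$ is a section of $\mathcal I\oplus\mathcal O$ over $\Omega$. By (18), its length is $O(\lambda_k)$ where $\rho\ge\delta_k$. The ellipsoids centred on $\operatorname{supp}d\chi$ lie in $\{\delta_k\le\rho\le9\delta_k\}$. So Proposition 3 and (16) give $y_k$ with $[y_k-\chi\cdot(f,1)]_k\lesssim1$.

The squared length of $(F_k,1)-\chi\cdot(f,1)$ is $|\chi u_k|^2+\lambda_k^2|1-\chi|^2$. The second term is controlled by (16). For the first, $r_i\asymp r_k$ on $\operatorname{supp}\chi$ when $i\ge k$, so
$$[\chi u_k]_k\lesssim\sum_{i\ge k}(\delta_i/\delta_k)^{\beta/2}[f_i]_i\lesssim1.$$
This proves (20).

*Step 3: returning to $A^2_\alpha$.* For a holomorphic pair $x=(g,\phi)$ on $\Omega_k$, put
$$\pi x=\phi f-g=-(g-\phi F_k)+\sum_{i\ge k}\phi f_i.\tag{21}$$
By the hypotheses on $\mathcal M$, the map $\pi$ sends $(\mathcal I\oplus\mathcal O)(\Omega_k)$ into $\mathcal M$.

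The mean value inequality on the ellipsoids $P^k_\zeta$, Fubini's theorem and (15) give
$$\sum_{i\ge k}([\phi f_i]_i^\circ)^2\le\int_{\Omega_{k+1}}|\phi|^2\,d\mu\lesssim\int_{r_k>\delta_k/4}|\phi|^2\lambda_k^2r_k^\alpha\le[x]_k^2.$$
Let $x'=(g',\phi')$ be another holomorphic pair. The same argument, applied on $P_\zeta^k$ to $\phi'-\bar\zeta_j\phi$, gives
$$\sum_{i\ge k}([(\phi'-\bar z_j\phi)f_i]_i^\circ)^2\lesssim[x'-\bar z_jx]^2_{k,\beta-1}+\delta_k[x]_k^2.$$
Apply (9) and (10), with $a=\alpha\pm1$, to each term of (21), and sum using (11). The result is
$$\|\pi x\|_\alpha+\delta_k^{-1/2}\|\pi x\|_{\alpha+1}\lesssim[x]_k,\tag{22}$$
$$\|\pi x'-M_j^*\pi x\|_\alpha\lesssim[x'-\bar z_jx]_{k,\beta-1}+\delta_k^{1/2}[x]_k.$$
If $x$ is a section of $\mathcal I\oplus\mathcal O$, choose $x'$ by (13). Then $\pi x'\in\mathcal M$, so
$$\|P_{\mathcal M^\perp}M_j^*\pi x\|\lesssim\delta_k^{1/2}[x]_k.\tag{23}$$

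*Step 4: summation.* By (20) and (22), the functions $\pi y_k=u_k-\pi x_k$ are bounded in $A^2_\alpha$ and tend to $0$ in $A^2_{\alpha+1}$. They therefore tend to $0$ weakly in $A^2_\alpha$. Since $\pi y_K=f$,
$$f=\sum_{k\ge K}\pi(y_k-y_{k+1})\qquad\text{weakly}.$$
The difference $y_k-y_{k+1}=x_{k+1}-x_k-(f_k,0)$ is a section of $\mathcal I\oplus\mathcal O$ over $\Omega_{k+1}$, and its norm $[\cdot]_{k+1}$ is bounded. By (23),
$$\|P_{\mathcal M^\perp}M_j^*f\|\lesssim\sum_{k\ge K}\delta_k^{1/2}\lesssim\delta_K^{1/2}.\qquad∎$$

## 6. Proof of Main Theorem

*Proof of (a).* We use the following consequence of the minimax principle. If an operator maps the unit ball of a subspace of codimension $p$ to within $\varepsilon$ of a subspace of dimension $q$, then its singular value $s_{p+q+1}$ is at most $\varepsilon$.

Fix $K\ge1$, and put $t_k=2^{(K-k)/2}$ for $k<K$. With the decomposition of Lemma 5, let
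$$\mathcal Y_K=\{f\in A^2_\alpha:\ f_k\in Y_{k,t_k}\text{ for all }k<K\}.$$
Its codimension is at most $C\sum_{k<K}2^{n(K+k)/2}\lesssim2^{nK}$. For $f\in\mathcal Y_K$ and $k<K$, Lemma 6 gives
$$f_k=\sigma_k+e_k,\qquad\sigma_k\in\mathcal I(\Omega_{k+1})\subset\mathcal M,\qquad[e_k]_{k+1}\lesssim e^{-t_k/16}[f_k]_k.$$

Consider first the operator $J:A^2_{\alpha-2}\to\mathcal M^\perp$ given by $Jf=P_{\mathcal M^\perp}f$. If $\|f\|_{\alpha-2}\le1$, then $[f_k]_k\lesssim\delta_k$ by Lemma 5. If also $f\in\mathcal Y_K$, then (9) gives
$$\|Jf\|\lesssim\sum_{k<K}\delta_ke^{-t_k/16}+\sum_{k\ge K}\delta_k\lesssim\delta_K.$$
Hence $J\in\mathcal S^{n,\infty}$.

Next consider $X_j=P_{\mathcal M^\perp}M_j^*|_{\mathcal M}$. Let $f\in\mathcal M\cap\mathcal Y_K$ with $\|f\|\le1$, and put $\sigma=\sum_{k<K}\sigma_k$. Then
$$f-\sigma=\sum_{k<K}e_k+\sum_{k\ge K}f_k,\qquad\Bigl[\sum_{k<K}e_k\Bigr]_K\lesssim\sum_{k<K}t_k^\beta e^{-t_k/16}\lesssim1.$$
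After absorbing the first sum into $f_K$, Proposition 7 gives $\|X_j(f-\sigma)\|\lesssim\delta_K^{1/2}$.

For each $k<K$ we have $[\sigma_k]_{k+1}\lesssim1$. Choose $\sigma_k'\in\mathcal I(\Omega_{k+1})$ by (13), for the Euclidean metric. By (10), $\|M_j^*\sigma_k-\sigma_k'\|_{\alpha-2}\lesssim\delta_k^{-1/2}$. Summing over $k$,
$$X_j\sigma=Jh\qquad\text{with}\quad\|h\|_{\alpha-2}\lesssim\delta_K^{-1/2}.$$
Now $J$ is within $O(\delta_K)$ of an operator of rank at most $2^{nK}$. So $X_jf$ is within $O(\delta_K^{1/2})$ of a subspace of dimension at most $2^{nK}$ that does not depend on $f$. Since $K$ was arbitrary, $X_j\in\mathcal S^{2n,\infty}$.

The commutator $[P_{\mathcal M},M_j]$ is $X_j^*$, extended by zero. Finally,
$$[S_j,S_l^*]=P_{\mathcal M^\perp}[M_j,M_l^*]|_{\mathcal M^\perp}+X_lX_j^*.$$
By (T), the first term factors through $J$. Both terms thus belong to $\mathcal S^{n,\infty}$. ∎

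*Proof of (b).* Take an $n$-dimensional irreducible component of $V\cap\Omega_0$ that meets $\Omega$. Removing a proper analytic subset leaves a connected manifold $V'$ on which the spaces $\{s(z):s\in\mathcal I_z\}$ have constant dimension, less than $N$. The component is not compact, so $\rho$ takes both signs on $V'$.

By strict plurisubharmonicity, the real Hessian of $\rho|_{V'}$ has rank at least $n\ge2$ at every critical point. The critical set thus lies locally in submanifolds of real codimension two, and does not disconnect $V'$. Hence $V'$ meets $\partial\Omega$ transversally at some point $p$.

Near $p$, choose a holomorphic vector field $X$ tangent to $V'$ with $X\rho\ne0$. Choose also a nonvanishing holomorphic row vector $e$ such that $ef=0$ on $V'$ for all sections $f$ of $\mathcal I$. Let $w\in V'\cap\Omega$ be close to $p$, and put $t=\rho(w)$ and $\kappa=m+(\alpha+d+1)/2$. Since $n\ge2$, there is a unit vector $\xi\in T_wV'$ with $\partial\rho_w(\xi)=0$. The functionals
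$$\ell_w(f)=t^{\kappa+1}X^{m+1}(ef)(w),\qquad\ell_w'(f)=t^{\kappa+3/2}\,\partial_\xi X^{m+1}(ef)(w)$$
vanish on $\mathcal M$.

We use the ellipsoids for $\delta=0$. Let $E_w(f)^2$ be the part of $\|f\|_\alpha^2$ that comes from $P_w(\frac18)$. On $P_w(\frac1{16})$, the derivatives of $f$ of order at most $m$ are $O(t^{-\kappa}E_w(f))$. A further derivative costs a factor $t^{-1}$, but only $t^{-1/2}$ in the direction $\xi$. Therefore $|\ell_w(f)|+|\ell'_w(f)|\lesssim E_w(f)$, and by the Leibniz rule
$$\begin{aligned}\ell_w((z_j-w_j)f)&=O(t\|f\|),\\ \ell'_w((z_j-w_j)f)&=t^{1/2}\xi_j\,\ell_w(f)+O(t\|f\|).\end{aligned}\tag{24}$$

We also have $\|\ell_w\|\gtrsim1$. To see this, consider the Levi polynomial
$$\Lambda(z)=2t+2\sum_i\partial_i\rho(w)(z-w)_i+\sum_{i,l}\partial_i\partial_l\rho(w)(z-w)_i(z-w)_l.$$
Near $p$ it satisfies $\operatorname{Re}\Lambda\ge t+\rho(z)+c|z-w|^2$. So $|\Lambda|\gtrsim t+\rho(z)+\Gamma(z,w)$ for $z\in\Omega$ near $p$. Let $R$ be a large integer, and let $\chi$ be a cutoff with small support that equals $1$ near $p$. The form $\Lambda^{-R}\bar\partial\chi$ is closed and smooth on a fixed $\Omega^\delta$, with bounds uniform in $w$. It therefore equals $\bar\partial v$, with $v$ bounded in $C^{m+1}(\overline\Omega)$. For $f=(\chi\Lambda^{-R}-v)\,e(p)^*$ we obtain
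$$\|f\|_\alpha\lesssim t^{(\alpha+d+1)/2-R}\lesssim|\ell_w(f)|,$$
as required.

Let $g_w\in\mathcal M^\perp$ represent $\ell_w$, so that $\|g_w\|\asymp1$. The first relation in (24) gives $\|(S_j-w_j)^*g_w\|\lesssim t$. The second, with $f=g_w$, gives $\|(S_j-w_j)g_w\|\ge ct^{1/2}|\xi_j|-Ct$. For $A=\sum_j[S_j^*,S_j]$ and $w$ close enough to $p$, it follows that
$$\langle Ag_w,g_w\rangle=\sum_j\bigl(\|(S_j-w_j)g_w\|^2-\|(S_j-w_j)^*g_w\|^2\bigr)\gtrsim\rho(w).$$

Choose a maximal family of such points $w_i$ for which the $P_{w_i}(\frac18)$ are disjoint. Then $\sum_i|\langle f,g_{w_i}\rangle|^2\lesssim\|f\|^2$, so the $g_{w_i}$ are the images of an orthonormal sequence under a bounded operator. If $A\in\mathcal S^n$, we would therefore have $\sum\rho(w_i)^n<\infty$.

By maximality, however, the $P_{w_i}$ cover the part $V''$ of $V'\cap\Omega$ near $p$. By transversality, $V''\cap P_{w_i}$ has $2n$-dimensional volume $O(\rho(w_i)^{n+1})$. Hence
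$$\sum_i\rho(w_i)^n\gtrsim\int_{V''}\rho^{-1}\,d\mathrm{vol}_{2n}=\infty,$$
and $A\notin\mathcal S^n$. ∎

We make no claim of sharpness when $n=1$, or when the top-dimensional components of $V$ only touch $\overline\Omega$ from outside. The quotient can then be smaller than $\dim V$ suggests, and may even be zero.
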